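\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qd}{\mathrm{Qd}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\title{$\Qd(p)$-free groups of rank two act freely and smoothly on $S^n \times S^m$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Every $\Qd(p)$-free finite group of rank two is shown to act freely and smoothly on a product of two spheres. In particular, a group of odd order has such an action if and only if its rank is at most two. The actions come from surgery, and the obstruction is removed by an explicit algebraic null-cobordism.
\end{abstract}

The rank of a finite group is the largest $r$ such that it contains $(\Z_p)^r$ for some prime $p$. By work of Smith \cite{Sm}, Milnor \cite{Mi}, and Madsen, Thomas and Wall \cite{MTW}, a finite group acts freely on some sphere exactly when it has rank at most one and its involutions are central. A group acting freely on a product of two spheres has rank at most two \cite{He}, but the obvious analogues of Milnor's condition fail. E.~Stein \cite{St} found free PL actions of products of dihedral groups. J.~F.~Davis \cite{D1} disproved a conjecture of Lewis with a free smooth action of $S_3\times S_3$ on $S^3\times S^3$. I.~Hambleton \cite{Ha} then showed that any product of two groups of rank one acts freely and smoothly on some $S^n\times S^n$. Free smooth actions on products of two spheres are also known for $p$-groups of rank two and for finite subgroups of $SU(3)$ \cite{ADU,UY}.

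More is known up to homotopy. Let $\Qd(p)=(\Z_p\times\Z_p)\rtimes SL_2(\F_p)$. Following \cite{HY}, call a group \emph{$\Qd(p)$-free} if for no odd prime $p$ does it have a subquotient $H/K\cong\Qd(p)$ with $|K|$ prime to $p$. Extending work of Adem and Smith \cite{AS}, M.~Jackson \cite{Ja} proved that such a group of rank two acts freely on a finite complex homotopy equivalent to $S^n\times S^m$. By \cite{D2} it therefore acts freely and smoothly on a product of three spheres.

We will show that two spheres suffice. This covers all groups of rank two which have odd order, and all whose Sylow subgroups at odd primes are abelian, such as $A_7$ and $M_{11}$. We also give a criterion for the spheres to have equal dimension, which contains Hambleton's theorem. Our dimensions are large, so the particular dimensions in \cite{D1,St} are not recovered. The case of $\Qd(p)$ itself is not settled here.

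\medskip

Throughout, $G$ is a finite group of rank at most two, and representations are complex. A \emph{system} $V$ is a choice of a nonzero representation of each subgroup of prime power order, compatible up to isomorphism with restriction and with conjugation in $G$. We write $V$ for each of these representations. A representation of a Sylow subgroup \emph{respects fusion} if its character agrees on elements conjugate in $G$. Such representations, one for each prime, determine a system once they are replaced by multiples of a common dimension. A system is \emph{effective} if $V^A=0$ for all subgroups $A\cong\Z_p\times\Z_p$. We use three known results.

\begin{itemize}
\item[(a)] If $G$ is $\Qd(p)$-free, it has an effective system \cite[Theorem 47]{Ja}.

\item[(b)] $G$ acts on a finite-dimensional contractible complex $B$ with stabilizers of prime power order (\cite{LN}; see also \cite[Theorem 2.1]{HY}).

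\item[(c)] Suppose the stabilizers of a finite-dimensional $G$-complex lie in a family of subgroups which carries compatible representations. Then some common multiple of these representations is realized by the fibers of a $G$-vector bundle over the complex \cite[Theorem 2.7]{LO}.
\end{itemize}

In (b) we may take $B$ countable and locally finite, and then replace it by an open regular neighborhood in a representation. So we assume that $B$ is a smooth $G$-manifold. By Smith theory, $B^P$ is nonempty and connected whenever $P$ has prime power order. The idea of fibering over $B$ is taken from Hambleton and Yal\c c\i n \cite{HY}, and equivariant vector bundles as in (c) were used to construct free actions in \cite{UY}.

Fix an effective system $V$. We first adjust it at the prime 2. An involution $z$ of a Sylow 2-subgroup $P$ is \emph{isolated} if it is conjugate in $G$ to no other element of $P$. In that case no 2-subgroup contains two conjugates of $z$. Hence distinct conjugates of $z$ do not commute, and $z$ is central in every 2-subgroup containing it.

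If there is an isolated involution, we fix one, $z$, and replace $V$ at the prime 2 by a multiple of the representation of $P$ induced from the sign character of $\langle z\rangle$. The new character is $-\dim V$ on conjugates of $z$ and zero on the other nontrivial 2-elements. The system is still effective, since $P$ has rank at most two and so each of its Klein 4-subgroups contains $z$.

If there is no isolated involution, then every nontrivial character of every elementary abelian 2-subgroup $A$ occurs in $V$. Indeed, the kernel of $V$ in $P$ contains no Klein 4-group. If it were nontrivial, it would have a unique involution, which would be isolated. So $V$ is faithful on $P$, and an involution acting as $-1$ would again be isolated. Thus each involution has both eigenvalues $\pm1$. Since $V^A=0$ when $|A|=4$, the claim follows.

By a \emph{pair} $(K,\sigma)$ we mean a subgroup $K$ of $G$ with a character $\sigma:K\to\{\pm1\}$. A pair is \emph{balanced} if $V\otimes\sigma\cong V$ over each 2-subgroup of $K$. It is \emph{full} if, on each elementary abelian 2-subgroup of $K$, the character $\sigma$ is trivial or occurs in $V$. Both properties pass to subgroups, and both hold if $\sigma$ is trivial.

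Suppose $K$ is a 2-group and $(K,\sigma)$ is full. The Euler class of $(V\oplus\C)\otimes\sigma$ then vanishes on all elementary abelian subgroups. By Quillen's theorem \cite{Qu} its reduction mod 2 is nilpotent. So is the integral class, since $|K|$ annihilates $H^{>0}(K;\Z)$. Choose an odd $j$ so that all these classes have $j$-th power zero. After replacing $V$ by any multiple of $jV$, we have
\begin{equation}\label{euler}
e\big((V\oplus\C^j)\otimes\sigma\big)=0\in H^*(K;\Z)
\end{equation}
for every full pair with $K$ a 2-group.

By (c) we may assume that $V$ is realized by a $G$-vector bundle $\zeta$ over $B$ whose real rank $a$ is divisible by 8. Let $N$ be the sphere bundle of $(j+3)\zeta$. Its fiber is $S^n$, where $n+1=(j+3)a$. The nontrivial stabilizers of $N$ are $p$-groups of rank one. Such a group has a unique subgroup $C$ of order $p$, and it acts freely on the sphere of the representation induced from the reduced regular representation of $C$. Suitable multiples of these representations have a common dimension $k$, with character $-k/(p-1)$ on elements of order $p$ and zero on the other nontrivial elements. They are therefore compatible, and (c) gives a $G$-vector bundle $\eta$ over $N$ on whose sphere bundle $G$ acts freely. Put
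$$\xi=\Lambda^*\C^{j+1}\otimes r\eta,\qquad X=S(\xi\oplus\xi),$$
where $r$ is a multiple of the order of $\widetilde K_0(\Z G)$, a finite group by \cite{Sw}. The real rank $c$ of $\xi$ is divisible by 8. The fiber of $X\to N$ is $S^m$ with $m+1=2c$. We take $r$ large enough that $m\geq n$, and set $d=n+m$.

Thus $X$ is a smooth free $G$-manifold, fibered over $B$. The inclusion of each fiber $F=F_b$ is a homotopy equivalence. Since $n$ is odd and $m\ge n$, we have $\pi_n(BU(c))=0$, so $F$ is diffeomorphic to $S^n\times S^m$. The complex structures orient the fibers, giving a $G$-invariant class $[F]\in H_d(X)$. Let $\tau$ denote the bundle of tangents along the fibers, both on $X$ and on its quotients.

We use a form of Burnside ring induction (compare \cite{Dr,MTW}). Let $H$ be a subgroup of $G$. The transfer of finite coverings defines a ring map from the Burnside ring of $H$ to the stable cohomotopy ring $\pi^0(X/H)$. Suppose $H_i$ are subgroups of $H$ whose indices have greatest common divisor 1, and choose $S_1=\sum n_i[H/H_i]$ of cardinality 1. As $X/H$ is connected and finite-dimensional, $(1-S_1)^l$ maps to zero for some $l$. Expanding $1-(1-S_1)^l$ gives a finite $H$-set $S$ with an invariant sign function $\epsilon:S\to\{\pm1\}$. It is a disjoint union of nonempty products of the $H/H_i$, and it represents $1\in\pi^0(X/H)$. We call it a \emph{unit set} built from the $H_i$.

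\begin{proposition}
For each subgroup $H$, the space $X/H$ has the homotopy type of a finite Poincar\'e complex of dimension $d$. There are normal bordism classes $\rho_H$ of smooth degree one normal maps to $X/H$, with normal bundle $-\tau$ and compatible with passage to covers, with the following property. If $P$ has prime power order and $b\in B^P$, then $\rho_P$ is the class of the homotopy equivalence $F_b/P\to X/P$.
\end{proposition}

\begin{proof}
The chain complex of $S(k\eta)$ is free and finite-dimensional with finitely generated homology, so it has a finiteness obstruction in $\widetilde K_0(\Z G)$. By the Thom isomorphism, the chain complex of $(S((k+1)\eta),S(k\eta))$ is equivalent to an even suspension of that of $S(\eta)$. The obstruction for $S(k\eta)$ is thus $k$ times that for $S(\eta)$, and it vanishes when $r$ divides $k$. Hence $X/G$ and its covers are homotopy finite. The same argument applies over the sphere bundle of any summand of $(j+3)\zeta$.

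Let $\mathcal N(H)$ be the bordism group of closed smooth $d$-manifolds with a map $f:M\to X/H$ and a stable isomorphism $TM\cong f^*\tau$. This is $\pi_0$ of the Thom spectrum of $-\tau$ over $X/H$. These groups have induction and transfer maps satisfying the double coset formula, and the resulting action of the Burnside ring factors through $\pi^0(X/H)$.

For $P$ of prime power order, the class $\rho_P\in\mathcal N(P)$ of $F_b/P$ does not depend on $b$, because $B^P$ is connected. These classes are therefore compatible with transfer and conjugation. Let $S=\sum\epsilon_i[G/P_i]$ be a unit set built from the Sylow subgroups, and put $\rho_G=\sum\epsilon_i\ind\rho_{P_i}$. By the double coset formula its transfer to $P$ is $S\cdot\rho_P=\rho_P$. Define $\rho_H$ to be its transfer to $H$.

The homology class $[X/H]$ carried by $\rho_H$ transfers to $[F]$. Since $X\simeq F$, cap product with $[X/H]$ is a $\Z H$-chain equivalence. So $X/H$ is a Poincar\'e complex and $\rho_H$ has degree one.
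\end{proof}

Let $\theta(H)\in L_d^h(\Z H)$ be the surgery obstruction of $\rho_H$. It vanishes if and only if $\rho_H$ contains a homotopy equivalence \cite{Wa}, and hence it vanishes when $H$ has prime power order. For other subgroups we will make a null-cobordism from a subset $T\subset X$ which carries half of $X$. Two choices of $T$ are needed.

Write a point of $X$ as $x=(v,y)$, where $v\in(j+3)\zeta_b$ and $y=(y_1,y_2)\in(\xi\oplus\xi)_v$ are nonzero vectors, each taken up to positive scalars. Fix an invariant metric on $\zeta$ and an invariant connection on $\eta$. By $x+(v',y')$ we mean the point with first coordinate $v+v'$, whose second coordinate is the parallel transport of $y+y'$ along the segment from $v$ to $v+v'$. Transport preserves the conditions $y_1=0$ and $y_2=0$.

\begin{itemize}
\item[(I)] Split $(j+3)\zeta$ into two equal halves, so that $v=(v_1,v_2)$. Put
$$T=\{v_1=0\},\qquad v'=(v_2,0),\qquad y'=0.$$

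\item[(II)] Split $(j+3)\zeta$ as $\zeta\oplus(\C^{j+1}\otimes\zeta)\oplus\zeta$, so that $v=(v_1,v_2,v_3)$. Let $T_1=\{v_1=0,\ y_1=0\}$ and $T_2=\{v_1=0,\ v_2=0\}$. Put
$$T=T_1\cup T_2,\qquad v'=(v_3,0,0),\qquad y'=(y_2,0).$$
\end{itemize}

In both cases $h_t(x)=x+t(v',y')$ is an equivariant flow preserving the fibers $F_b$. The points $h_1(x)$ and $h_{-1}(x)$ never both lie in $T$. In case (I) this would force $v=0$. In case (II) it would force $v_1=v_3=0$, so $v_2\ne0$, and then $y_1\pm y_2=0$, which is impossible. Let
$$U=X-T,\qquad \Omega=X\times X-T\times T,\qquad \delta=(h_1,h_{-1}):X\to\Omega,$$
and let $\omega=\delta_*[F]\in H_d(\Omega)$.

For a pair $(K,\sigma)$, let $g\in K$ act on $X\times X$ diagonally, followed by the interchange of factors if $\sigma(g)=-1$. The diagonal $\Delta:X\to X\times X$ is equivariant for this action. We write $H_*^K$ for the homology of the Borel construction, so that $[X/K]\in H_d^K(X)$.

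\begin{lemma}\label{diag}
\begin{enumerate}
\item The complex $C(X,U)$ is equivalent to a finite free $\Z G$-complex. The class $\omega$ is invariant under $G$ and under the interchange of factors. Slant product with its image in $H_d(\Omega,U\times X)=H_d(X\times U,U\times U)$ gives isomorphisms $H^i(X,U)\to H_{d-i}(U)$.

\item Let $(K,\sigma)$ be balanced in case \textup{(I)}, or full in case \textup{(II)}. Then there is a class $\omega_K\in H_d^K(\Omega)$ whose image in $H_d^K(X\times X)$ is $\Delta_*[X/K]$ and whose transfer to $H_d(\Omega)$ is $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. In case (II) put $T_3=T_1\cap T_2$. Each $T_i$, and $T$ in case (I), is the sphere bundle of $\xi$ or $2\xi$ over the sphere bundle of a summand of $(j+3)\zeta$, and it has a complex normal bundle in $X$. Its finiteness obstruction vanishes by the proof of the proposition. The first assertion now follows from the Thom isomorphism and, in case (II), the Mayer--Vietoris sequence.

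The map $\delta$ is $G$-equivariant. Multiplying $(v',y')$ by $e^{i\alpha}$, $0\le\alpha\le\pi$, gives a homotopy in $\Omega$ from $\delta$ to its transpose. So $\omega$ is invariant. The slant product is the composite
$$H^i(X,U)\cong H^i(F,F-T)\cong H_{d-i}(F\cap T)\cong H_{d-i}(T)\xrightarrow{\ h_{-2}\ }H_{d-i}(U),$$
where the second isomorphism is duality in $F$. It remains to see that $h_{-2}:T\to U$ is a homology equivalence.

In case (I) it is a map of sphere bundles covering the homotopy equivalence $(0,v_2)\mapsto(-2v_2,v_2)$. In case (II) it is given by
$$(0,v_2,v_3;\,y_1,y_2)\mapsto(-2v_3,v_2,v_3;\,y_1-2y_2,y_2).$$
Cover $T$ by its open subsets $\{v_3\ne0\}$ and $\{v_2\ne0\}$, and cover $U$ by $\{v_1\ne0\}$ and $\{v_2\neq0,\ y_1\ne0\}$. The map respects these covers. The two subsets of $T$ and their intersection retract to the iterated sphere bundles with fiber coordinates $(v_3;y)$, $(v_2;y_2)$ and $(v_2;v_3;y_2)$. The corresponding subsets of $U$ retract to those with coordinates $(v_1;y)$, $(v_2;y_1)$ and $(v_2;v_1;y_1)$. The formula shows that the map is an equivalence on all three, and Mayer--Vietoris applies.

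\smallskip
2. Let $K_0=\ker\sigma$. For $K_0$ the class $\omega_{K_0}=\delta_*[X/K_0]$ will do. Inducing a solution from a subgroup $K'$ gives a class with image $[K:K']\Delta_*[X/K]$ and, by part 1, with transfer $[K:K']\omega$. Since $[K:K_0]\le 2$, it suffices to treat a Sylow 2-subgroup of $K$. So assume that $K$ is a 2-group and $\sigma\ne1$, and take $F=F_b$ with $b\in B^K$.

In case (I) there is a linear isomorphism $\iota$ from the second half of $(j+3)V$ to the first with $\iota(gv_2)=\sigma(g)g\,\iota(v_2)$. Using $v'=(\iota v_2,0)$ in place of $(v_2,0)$ in $\delta$ gives a $K$-map $F\to\Omega$. Shrinking $v'$ deforms it equivariantly to $\Delta$ in $X\times X$. It is nonequivariantly homotopic to $\delta$ in $\Omega$, since complex general linear groups are connected. The image of $[F/K]$ is the required class.

In case (II) we first work in the larger space
$$\Omega'=X\times X-(T_1\times T_1)-(T_2\times T_2).$$
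For $u\in\C^{j+1}$, let $J(u)$ be the sum of exterior multiplication by $u$ and its adjoint, acting on $\Lambda^*\C^{j+1}$ and hence on $\xi$. This operator is real linear in $u$, and is invertible when $u\ne0$. Let $\Sigma_0\subset\Sigma$ be the unit spheres of $(V\oplus\C^j)\otimes\sigma\subset(V\oplus\C^{j+1})\otimes\sigma$. For $x=(v,y)\in F$ with $|v|=1$, and $(w,u)\in\Sigma$, put
$$\Phi(x;w,u)=\big(x+(v'',y''),\ x-(v'',y'')\big),$$
where
$$v''=(w/2,\ u\otimes v_3,\ 0),\qquad y''=(J(u)y_2,\ 0).$$
For $|t|\le1$ the vectors $v+tv''$ and $y+ty''$ are nonzero. So $\Phi$ is a $K$-map, equivariantly homotopic in $X\times X$ to projection followed by $\Delta$.

The image of $\Phi$ lies in $\Omega'$. For if both coordinates lie in $T$, then $v_1=w=0$, so $u\ne0$. They cannot then both lie in $T_1$, which would give $y=0$, or both in $T_2$, which would give $v=0$.

By (\ref{euler}) and the Gysin sequence, $[F/K]$ lifts to a class $\gamma\in H_d^K(F\times\Sigma_0)$. The class $\omega'=\Phi_*\gamma\in H_d^K(\Omega')$ maps to $\Delta_*[X/K]$. Let $u_0$ be the last basis vector of $\C^{j+1}$. The inclusion $\Sigma_0\to\Sigma$ is $K_0$-homotopic to the constant map at $(0,u_0)$. Moreover $\Phi(\,\cdot\,;0,u_0)$ is $K_0$-homotopic to $\delta$ in $\Omega'$, through the displacements
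$$(tv_3,\ (1-t)u_0\otimes v_3,\ 0),\qquad (J_ty_2,\ 0),$$
where $J_t$ is a path of invertible matrices from $J(u_0)$ to the identity. Hence the transfer of $\omega'$ to $K_0$ is the image of $\omega_{K_0}$.

The difference $\Omega'-\Omega$ is the union of the disjoint closed subsets $R_1=\Omega'\cap(T_1\times T_2)$ and $R_2=\Omega'\cap(T_2\times T_1)$. By excision, $C(\Omega',\Omega)\simeq C_1\oplus C_2$ with $C_i=C(\Omega',\Omega'-R_i)$. The summands are preserved by $K_0$ and interchanged by the rest of $K$. By Shapiro's lemma, transfer followed by the first projection is an isomorphism
\begin{equation}\label{shapiro}
H_*^K(\Omega',\Omega)\cong H_*(K_0;C_1).
\end{equation}
It follows that $\omega'$ vanishes in $H_d^K(\Omega',\Omega)$, so it lifts to a class $\omega_K\in H_d^K(\Omega)$. Then
$$\tr_{K_0}\omega_K-\omega_{K_0}=\partial(\beta_1,\beta_2),\qquad \beta_i\in H_{d+1}(K_0;C_i).$$
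By (\ref{shapiro}) we can change the lift so that $\beta_1=0$. Transferring to the trivial group gives $\tr\omega_K-\omega=\partial(0,\beta)$, and the left side is $K$-invariant. If $\partial:H_{d+1}(\Omega',\Omega)\to H_d(\Omega)$ is injective, then $(0,\beta)$ is $K$-invariant, so $\beta=0$ and we are done.

It therefore suffices to show that $H_{d+1}(\Omega')=0$. The homology of $X$, and that of each pair $(X,X-T_i)$, is free on four generators, in degrees congruent to $0,-1,-1,-2$ mod 8. The first of these degrees is $0$ for $X$, and is the codimension of $T_i$ for the pair. Now $d+2=(j+3)a+2c$ is divisible by 8. The K\"unneth formula gives
$$H_{d+1}(X^2)=0,\qquad H_{d+3}(X^2,X^2-T_3^2)=0.$$
It also gives $H_{d+2}(X^2,X^2-T_i^2)=0$ for $i=1,2$. Indeed, twice the codimension is $2a+2c$ or $2(j+2)a$, and both are less than $d+2$ because $m\ge n$. By Mayer--Vietoris $H_{d+2}(X^2,\Omega')=0$, and hence $H_{d+1}(\Omega')=0$.
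\end{proof}

A two-element subset of an $H$-set determines a pair $(K,\sigma)$, where $K$ is the stabilizer of the subset and $\sigma(g)$ is the sign of the permutation which $g$ induces on it. We call these the pairs of the $H$-set.

\begin{lemma}\label{induct}
Let $H_i$ be subgroups of $H$ whose indices have greatest common divisor $1$, and suppose $\theta(H_i)=0$ for all $i$. If the pairs of the sets $H/H_i$ are all balanced, or are all full, then $\theta(H)=0$.
\end{lemma}

\begin{proof}
Use the subset $T$ of (I) in the balanced case and that of (II) in the full case. Let $S$ be a unit set built from the $H_i$. If two points of $S$ are interchanged by an element of $H$, then they lie in the same product of the $H/H_i$ and differ in some coordinate. So Lemma \ref{diag}(2) applies to every pair of $S$. Each stabilizer $H_s$ is conjugate to a subgroup of some $H_i$, so $\rho_{H_s}$ contains a homotopy equivalence.

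Let $Z=S\times X$. The union of these homotopy equivalences over the orbits of $S$, taken with the signs $\epsilon$, is a normal map
$$f:M\xrightarrow{\ \simeq\ }Z/H\longrightarrow X/H$$
representing $S\cdot\rho_H=\rho_H$. We compute its obstruction by Ranicki's theory \cite{Ra}. The Umkehr map $t:\Sigma^\infty X_+\to\Sigma^\infty Z_+$ is the equivariant S-dual of the map of Thom spectra. Its quadratic construction $\psi_t$, evaluated on $[X/H]$, gives a quadratic Poincar\'e structure $\psi$ on the algebraic mapping cone of $t$. The cobordism class of this complex is $\theta(H)$.

Here $t=t_+-t_-$, where $t_\pm$ is the transfer for the covering $\epsilon^{-1}(\pm1)\times X\to X$. Indeed, if $\rho_M$ is the collapse class of $M$, then $t$ is characterized by the equation
$$(1\wedge t)\Delta\rho_H=(f\wedge1)\Delta\rho_M\in\pi_0(X^{-\tau}\wedge_HZ_+).$$
Since $\rho_M$ is the signed transfer of $\rho_H$, naturality of the transfer shows that $t_+-t_-$ satisfies this equation. The mapping cone is therefore $C(X)\otimes E$, where $E$ is the $H$-lattice
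$$E=\Z[S]\Big/\Big\langle\sum\epsilon(s)s\Big\rangle .$$
With $\Gamma=H\times\{\pm1\}$, the second factor acting by interchange, the quadratic structure is a class
$$\psi\in Q_d(C(X)\otimes E)=H_d^\Gamma(X\times X;E\otimes E).$$

The quadratic construction on the transfer of a covering is represented by its double points, that is, by the covering whose fibers are the unordered pairs of distinct sheets \cite{CR}. (The map $(t_\pm\wedge t_\pm)\Delta$ is the transfer for all ordered pairs of sheets, and $\Delta t_\pm$ is the part coming from equal sheets.) The sum formula for the quadratic construction \cite{Ra,CR} gives
$$\psi_t=\psi_{t_+}-\psi_{t_-}-[(t\otimes t_-)\Delta],$$
where the last term is induced from $H$ to $\Gamma$. Decomposing these coverings into components, we obtain a finite sum
\begin{equation}\label{psi}
\psi=\sum\pm\ind_K^\Gamma\big(\Delta_*[X/K]\otimes s\otimes s'\big).
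\end{equation}
In each term $(K,\sigma)$ is a pair of $S$ or has $\sigma$ trivial. The group $K$ is embedded in $\Gamma$ as the graph of $\sigma$, and it fixes $s\otimes s'$.

The transfer of $\psi$ to the trivial group is $\Delta_*[F]\otimes\lambda$, where
$$\lambda=\sum\pm\sum_{g\in\Gamma/K}g(s\otimes s')\in E\otimes E.$$
For a finite free $\Z H$-complex the $\Z H$-dual and the $\Z$-dual agree, and the duality map of a quadratic structure is given on homology by slant product with this transfer. Since $\psi$ is Poincar\'e, $\lambda:E^*\to E$ is an isomorphism.

Now consider the chain map $q:C(X)\otimes E\to C(X,U)\otimes E$. We have
$$Q_*(C(X,U)\otimes E)=H_*^\Gamma(X\times X,\Omega;E\otimes E),$$
so the relative group is $Q_{d+1}(q)=H_d^\Gamma(\Omega;E\otimes E)$. Replace each $\Delta_*[X/K]$ in (\ref{psi}) by the class $\omega_K$ of Lemma \ref{diag}. This gives a class in $Q_{d+1}(q)$ with boundary $\psi$. As $\omega$ is $\Gamma$-invariant, the transfer of this class to the trivial group is $\omega\otimes\lambda$. The duality map of the resulting quadratic pair is thus
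$$H^i(X,U)\otimes E^*\longrightarrow H_{d-i}(U)\otimes E=H_{d+1-i}(q),$$
the tensor product of $\lambda$ with the isomorphism of Lemma \ref{diag}(1). That lemma also shows that $C(X,U)\otimes E$ is equivalent to a finite free complex of dimension at most $d$. We have constructed a quadratic Poincar\'e null-cobordism of $(C(X)\otimes E,\psi)$, so $\theta(H)=0$.
\end{proof}

\begin{theorem}
Let $G$ be a finite group of rank at most two.
\begin{enumerate}
\item If $G$ is $\Qd(p)$-free, then it acts freely and smoothly on $S^n\times S^m$ for some odd $n$ and $m$.

\item Suppose each Sylow subgroup of $G$ acts freely on a product $S(V)\times S(W)$, where $V$ and $W$ are nonzero representations which respect fusion. Then $G$ acts freely and smoothly on $S^n\times S^n$ for some odd $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
1. Start with the effective system given by (a), and construct $X$ as above. We show that $\theta(H)=0$ for all subgroups $H$, by induction on the order of $H$. We may assume that $|H|$ is not a prime power. It is enough to find proper subgroups $H_i$ to which Lemma \ref{induct} applies.

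If all pairs $(K,\sigma)$ with $K\subset H$ are full, take the Sylow subgroups of $H$. This disposes of the case in which $G$ has no isolated involution. Otherwise let $z$ be the chosen one. On an elementary abelian 2-subgroup containing no conjugate of $z$, every character occurs in $V$. On one containing a conjugate $z'$, the characters which occur are those with value $-1$ at $z'$. Thus $(K,\sigma)$ is full whenever $\ker\sigma$ contains no conjugate of $z$. In particular we may assume, after conjugating $z$, that $z\in H$.

Suppose $z$ is not central in $H$. Take the centralizer $C_H(z)$, which has odd index, together with the Sylow subgroups $H_p$ for $p$ odd. A conjugate of $z$ lying in $H$ fixes no point of $H/H_p$. It fixes at most one point of $H/C_H(z)$, since distinct conjugates of $z$ do not commute. For a pair of one of these sets, $\ker\sigma$ fixes two points, so it contains no conjugate of $z$. All the pairs are therefore full.

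Suppose $z$ is central in $H$. Then it is the only conjugate of $z$ in $H$. Take the subgroups $H_p\langle z\rangle$ for all $p$ dividing $|H|$. As $z$ acts trivially on their coset spaces, every pair has $\sigma(z)=1$. On 2-subgroups of $H$ the character of $V$ is supported on $\langle z\rangle$, so these pairs are balanced. The subgroups are proper unless $H=H_p\times\langle z\rangle$ with $p$ odd. In that case $\langle z\rangle$ is the only nontrivial 2-subgroup of $H$, so all pairs are full and the Sylow subgroups can be used.

Hence $\theta(G)=0$, and $\rho_G$ contains a homotopy equivalence $M\to X/G$ with $M$ closed and smooth. Its universal cover $\widetilde M\to X$ and the inclusion $F\to X$ are homotopy equivalences which both represent $\rho_1$. Since $d+1$ is odd, $L_{d+1}(\Z)=0$, so a normal bordism between them can be surgered to an $h$-cobordism. Thus $\widetilde M$ is diffeomorphic to $F\cong S^n\times S^m$, and $G$ acts freely on it as the covering group.

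\smallskip
2. Taking multiples, we obtain systems $V$ and $W$. Both are effective, since $\Z_p\times\Z_p$ cannot act freely on a sphere. We check that the adjustment of $V$ at the prime 2 can be made without losing the hypothesis.

Suppose the Sylow 2-subgroup $P$ is nontrivial. Each of its involutions acts as $-1$ on $V$ or on $W$. Interchanging the two at this prime if necessary, suppose that a central involution $g$ acts as $-1$ on $V$. If no other involution does so, then $z=g$ is isolated, and all the other involutions act as $-1$ on $W$. If another involution $g'$ does so, then $z=gg'$ is the unique involution in the kernel of $V$, so it is isolated and central. As $P$ has rank two, its only involutions are then $g$, $g'$ and $z$, and we let the old $V$ play the role of $W$. In either case, when $V$ is replaced by the representation induced from the sign character of $\langle z\rangle$, every involution still acts as $-1$ on $V$ or on $W$. So the action on $S(V)\times S(W)$ is still free.

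We may now take $\eta$ to be pulled back from a bundle over $B$ realizing a multiple of $W$. Once $j$ is fixed, $\zeta$ and $\xi$ can be replaced independently by multiples. So we can arrange that $n=m$, and the proof of part 1 applies.
\end{proof}

For a product $G_1\times G_2$ of groups of rank one, the hypothesis of part 2 is satisfied by pulling back from the two factors the representations used to construct $\eta$. This recovers the theorem of \cite{Ha}.

\end{document}
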